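\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem*{MainThm}{{\rm 5.1.}~Theorem}
\newtheorem*{MainCor}{{\rm 5.2.}~Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fil}{\operatorname{Fil}}
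\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Dst}{D_{\mathrm{st}}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[$L$-functions not realized by Borcea-Voisin type varieties]{Automorphic
$L$-functions which are not realized by Calabi-Yau varieties of Borcea-Voisin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 11$ we construct a family of regular algebraic, essentially
self-dual cusp forms on $\GL_{12}$ over $\QQ$ with rational coefficients and of
motivic weight $n$. We prove that any bounded class of Calabi-Yau $n$-folds
realizes only a density zero subset of them. This gives a negative answer to the
question of Paranjape and Ramakrishnan, which asks for a realization by a
Calabi-Yau variety with an involution whose quotient is rational. Without the
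involution, a positive answer would contradict the boundedness conjecture for
Calabi-Yau varieties.

The proof applies the local Torelli theorem to $p$-adic $\LL$-invariants.
\end{abstract}

\maketitle

\section{Introduction}

Which $L$-functions come from Calabi-Yau varieties? The work on this problem
consists mostly of constructions. In this paper we prove that there is an
obstruction, and that it applies already to automorphic motives whose Hodge
numbers are all at most one.

B.~Mazur and D.~van Straten asked whether every newform of weight $k\geq 2$ with
rational coefficients occurs in the middle cohomology of a Calabi-Yau
$(k-1)$-fold over $\QQ$ (see \cite{HKS}). For $k=2$ this is the Eichler-Shimura
construction. N.~Elkies and M.~Sch\"utt found $K3$ surfaces for all known forms of
weight $3$ (\cite{ES}), and rigid Calabi-Yau threefolds over $\QQ$ give forms of
weight $4$ (\cite{GY}).

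In higher dimensions the main source of examples is the construction of C.~Borcea
and C.~Voisin (\cite{Bo}, \cite{Vo}), which produces tensor products of motives
from Calabi-Yau varieties with non-symplectic automorphisms. S.~Cynk and K.~Hulek
used it to obtain modular Calabi-Yau manifolds of every dimension (\cite{CH}).
D.~Burek extended it to products of a $K3$ surface with any number of elliptic
curves and computed the Hodge numbers and zeta functions (\cite{Bu}).

K.~Paranjape and D.~Ramakrishnan formulated the realization problem for all
general linear groups (\cite{PR}). Let $\pi$ be a regular algebraic, essentially
self-dual cusp form on $\GL_N$ over $\QQ$ with rational coefficients, normalized so
that its extreme Hodge types are $(n,0)$ and $(0,n)$. Regularity gives
$h^{n,0}=1$. They asked for a Calabi-Yau $n$-fold $X$ over $\QQ$ carrying the
motive of $\pi$, together with an involution $\tau$ such that $X/\tau$ is rational.
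The involution is what one needs to pass to Rankin-Selberg products by the
Borcea-Voisin construction.

We answer this question in the negative. Let $\mathcal S$ be the set of triples
$s=(a,b,c)\in\ZZ^3$ with $s\equiv(0,1,0) \pmod 7$ for which the point $P=(0,c)$ of
the elliptic curve
$$E_s\colon y^2=x^3+ax^2+bx+c^2$$
satisfies $14P\neq O$. We order triples by $\max(|a|,|b|,|c|)$. Then $\mathcal S$ has
density $7^{-3}$. For $s\in\mathcal S$ and $n\geq 11$ we construct a cusp form
$\pi_{s,n}$ from a cyclic cover of $E_s$ of degree $7$. A variety \emph{realizes}
$\pi_{s,n}$ if the Galois representations of $\pi_{s,n}$ embed in its middle
cohomology (Def.~\ref{realize}). The \emph{degree} of a Calabi-Yau variety is
measured geometrically and up to isomorphism in codimension one
(Def.~\ref{degree}).

\begin{MainThm}
Let $n\geq 11$. For every $s\in\mathcal S$ the representation $\pi_{s,n}$ is a
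regular algebraic, essentially self-dual cusp form on $\GL_{12}$ over $\QQ$, of
motivic weight $n$ and with rational coefficients. For every $v$, the set of
$s\in\mathcal S$ such that $\pi_{s,n}$ is realized by a Calabi-Yau $n$-fold over
$\QQ$ of degree at most $v$ has density zero.
\end{MainThm}

The varieties may be singular, and nothing is assumed about their primes of bad
reduction. Using the boundedness of rationally connected log Calabi-Yau pairs
(\cite{Bi}, \cite{HJ}) we obtain the following.

\begin{MainCor}
Let $n\geq 11$ and $m\geq 2$. For all $s\in\mathcal S$ outside a set of density
zero, $\pi_{s,n}$ is not realized by any Calabi-Yau $n$-fold $X$ over $\QQ$ which
has a group $G$ of at most $m$ geometric automorphisms with $X_{\Qb}/G$ rationally
connected. These cusp forms fall into infinitely many classes up to twist.
\end{MainCor}

The case $m=2$ answers the question of Paranjape and Ramakrishnan. By
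Theorem~\ref{main}, Yau's conjecture that Calabi-Yau manifolds of dimension $n$ form
finitely many algebraic families implies that almost all $\pi_{s,n}$ are realized by
no Calabi-Yau manifold at all. We do not prove this last statement unconditionally,
and we do not decide the original question for $\GL_2$. K.~Xu has recently announced
a bound for the Hodge numbers $h^{p,1}$ of Calabi-Yau manifolds of a given dimension
(\cite{Xu}). It excludes motives with very large $h^{n-1,1}$, but says nothing about
regular ones.

The obstruction is the local Torelli theorem. We start from a two-dimensional family
of abelian threefolds with real multiplication, obtained from dihedral covers as in
the work of J.-F.~Mestre and J.~Ellenberg (\cite{Me}, \cite{El}). We separate the
eigenspaces in the Hodge decomposition by tensoring with a Hecke character, in the
spirit of the half twists of B.~van Geemen (\cite{vG}). The resulting Hodge structure
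has two moduli, but its line $H^{n,0}$ depends on only one of them. This cannot
happen in a family of Calabi-Yau varieties.

The difficulty is that the varieties realizing different $\pi_{s,n}$ need not form
such a family. They could be isolated rational points of a large moduli space.
Following B.~Lawrence and A.~Venkatesh (\cite{LV}), we control rational points by a
$p$-adic period map. Unlike them, we work at primes of bad reduction, where the local
Galois representation has three continuous invariants. We show that a bounded class
of Calabi-Yau varieties attains only a thin set of values of these invariants
(Thm.~\ref{thin}).

In section 2 we construct parameter spaces for Calabi-Yau varieties of bounded
degree. In section 3 we construct the cusp forms and compute their $L$-functions.
Section 4 compares the $\LL$-invariants on the two sides, and section 5 finishes the
proof by a sieve.

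\section{Calabi-Yau varieties of bounded degree}

\subsection{Varieties of Borcea-Voisin type}

\begin{Def}\label{degree}
A \emph{Calabi-Yau variety} is a normal, geometrically integral projective variety
$X$ with canonical singularities such that $\omega_X\simeq\OO_X$ and
$H^1(X,\OO_X)=0$. A Calabi-Yau variety over a number field has \emph{degree at most
$v$} if $X_{\Qb}$ is isomorphic in codimension one to a normal subvariety $X'$ of
degree at most $v$ in a projective space.
\end{Def}

\begin{Rem}
A normal projective variety with $\omega_X\simeq\OO_X$ has canonical singularities
if and only if its resolution has $h^{n,0}\neq 0$. So the condition on singularities
is automatic in the realization problem. For the same reason $X'$ is again a
Calabi-Yau variety.
\end{Rem}

\begin{Thm}[\cite{Bi}, see also \cite{HJ}]\label{birkar}
Fix $n$ and $\varepsilon>0$. The rationally connected projective $n$-folds $Y$
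which carry an $\varepsilon$-lc pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\QQ0$ form a
bounded family up to isomorphism in codimension one.
\end{Thm}

\begin{Pro}\label{BV}
For all $n$ and $m$ there is a number $v$ with the following property. If $X$ is a
Calabi-Yau $n$-fold and $X_{\Qb}/G$ is rationally connected for some group $G$ of at
most $m$ automorphisms, then $X$ has degree at most $v$.
\end{Pro}

\begin{proof}
Put $Y=X_{\Qb}/G$ and write $K_X$ as the pull-back of $K_Y+\Delta$. The pair
$(Y,\Delta)$ is $\frac1m$-lc and $K_Y+\Delta\sim_\QQ0$. By Thm.~\ref{birkar}, $Y$ is
isomorphic in codimension one to a normal variety $Y'$ with a very ample divisor of
bounded degree. Let $X'$ be the normalization of $Y'$ in the function field of
$X_{\Qb}$, and let $A$ be the pull-back of this divisor. Then $X'$ is isomorphic to
$X_{\Qb}$ in codimension one, and $A$ is ample and free, with $A^n$ bounded. By
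Kawamata-Viehweg vanishing, $(n+1)A$ is $0$-regular with respect to $A$. Hence
$(n+2)A$ is very ample.
\end{proof}

\begin{Rem}
The generalized Borcea-Voisin varieties $(X_1\times\dots\times X_k)/\ZZ_d^{k-1}$ of
\cite{Bu} have an action of $\ZZ_d$ with quotient $\prod X_i/\ZZ_d$. So
Prop.~\ref{BV} applies to them whenever they are Calabi-Yau and all $X_i/\ZZ_d$ are
rationally connected.
\end{Rem}

\subsection{Parameter spaces}

We use the local Torelli theorem in the following form, which allows singular
fibres.

\begin{Thm}[{\cite{Ka}, \cite[\S2]{Am}}]\label{torelli}
Consider a projective family of Calabi-Yau $n$-folds over an irreducible
$\Qb$-variety $T$. There are a generically finite dominant morphism $T'\to T$, a
dominant morphism $T'\to B$ to a smooth variety, and a smooth projective family over
$B$, such that the two pull-backs to $T'$ are birational over $T'$, and the
derivative
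\begin{equation}\label{top}
T_bB\longrightarrow\operatorname{Hom}\bigl(H^{n,0}_b,H^{n-1,1}_b\bigr)
\end{equation}
is injective for general $b\in B$.
\end{Thm}

\begin{Def}
An \emph{admissible family} over a number field consists of a smooth projective
variety $S$ with a simple normal crossing divisor $\partial S$, a projective morphism
$\XX\to S$ of relative dimension $n$, and a dense open set
$B\subset S\setminus\partial S$, such that
\begin{enumerate}
\item $\XX\to S$ is weakly semistable in the sense of \cite{AK}, that is, toroidal
and flat, with reduced fibres and without horizontal boundary,
\item the fibres over $B$ have $h^{n,0}=1$, and \eqref{top} is injective for every
$b\in B$.
\end{enumerate}
\end{Def}

In particular $\XX\to S$ is log smooth, saturated and vertical, and it is smooth over
$S\setminus\partial S$.

\begin{Pro}\label{param}
For all $n$ and $v$ there are an integer $\delta$ and finitely many admissible
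families with the following property. Every Calabi-Yau $n$-fold over $\QQ$ of degree
at most $v$ is birational over $\Qb$ to a fibre $\XX_b$ of one of these families, where
$b\in B(\Qb)$ has degree at most $\delta$ over $\QQ$.
\end{Pro}

\begin{proof}
Let $X'$ be as in Def.~\ref{degree} and let $H$ be its hyperplane class. Then
$\dim|H|\leq n+v-1$, so the varieties $X'$ form a bounded family and have resolutions
$Z$ in a bounded family. Since $H^1(Z,\OO_Z)=0$, the group $\Cl(X_{\Qb})=\Cl(X')$ is
the quotient of $\operatorname{NS}(Z)\subset H^2(Z,\ZZ)$ by the classes of
exceptional divisors. Its rank and the order of its torsion subgroup are therefore
bounded.

The Galois group $G_\QQ$ acts on $\Cl(X_{\Qb})$ through a finite group. By Minkowski's
theorem this group has bounded order, so the class $H$ is defined over a field of
bounded degree. Over that field $|H|$ defines a rational map from $X$ to a
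Severi-Brauer variety, which splits over a further extension of degree at most $n+v$.
Thus $X'$ corresponds to a point of bounded degree of a fixed Hilbert scheme of finite
type.

Let $T$ be an irreducible component of the Zariski closure of the set of these
points. Being Calabi-Yau is a constructible condition, so Thm.~\ref{torelli} applies to
a dense open subset of $T$. By \cite[Thm.~0.3]{AK}, after an alteration of $B$, a
modification of the total space, and shrinking $B$, the resulting family is
admissible. A point in a suitable dense open subset of $T$ can be lifted to $T'$,
mapped to $B$ and lifted to the alteration. This multiplies its degree by a bounded
number and does not change the birational type of the fibre. The remaining points lie
in a proper closed subset of $T$, and we conclude by Noetherian induction.
\end{proof}

\section{Construction of the cusp forms}

Fix a primitive $7$-th root of unity $\zeta$ and put $F=\QQ(\zeta)$,
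$F^+=\QQ(\zeta+\zeta^{-1})$. Let $\sigma_j$ be the automorphism
$\zeta\mapsto\zeta^j$. For each prime $p$ we fix an embedding $\Qb\subset\Qb_p$.

\subsection{A family of curves and its periods}

Let $T\subset\mathbb A^3$ be the open set of $s=(a,b,c)$ for which $E_s$ is smooth and
$14P\neq O$. Choose a function $h_0$ on $E_s$ with divisor $7(P)-(7P)-6(O)$, and put
$h(Q)=h_0(Q)/h_0(-Q)$. The function $h$ does not depend on the choice of $h_0$. Let
$C_s$ be the smooth projective curve
$$C_s\colon z^7=h.$$
It is a $\mu_7$-cover of $E_s$ branched at the two points $\pm7P$, so it has genus $7$.
We have
$$H^1(C_s)=H^1(E_s)\oplus V_1\oplus\dots\oplus V_6,$$
where $V_j$ is the two-dimensional eigenspace on which $\zeta$ acts by $\zeta^j$. We
use this notation in all cohomology theories.

The involution $\iota(Q,z)=(-Q,z^{-1})$ exchanges $V_j$ and $V_{7-j}$ and acts by $-1$
on $H^1(E_s)$. Hence the Jacobian $A_s$ of $C_s/\iota$ is an abelian threefold. The
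correspondence $\zeta+\zeta^{-1}$ gives it real multiplication by $F^+$. For
$s\in T(\QQ)$ this multiplication is defined over $F^+$, and
$H^1(A_s)\simeq V_1\oplus V_2\oplus V_3$ as representations of $G_F$.

\begin{Lem}\label{periods}
Each $V_j$ has Hodge numbers $(1,1)$. Let $\tau_j$ be the multivalued map
$T(\CC)\to\PP^1$ given by the line $V_j^{1,0}$. Any two of $d\tau_1,d\tau_2,d\tau_3$
are generically linearly independent, and the image of $(\tau_1,\tau_2,\tau_3)$ is
Zariski dense in $(\PP^1)^3$.
\end{Lem}

\begin{proof}
We may assume that $P$ has infinite order. Let $\eta$ be an invariant differential on
$E_s$, and let $g_j$ be a function with divisor
$$j(-P)-j(P)-(-7P)+\bigl((2j-7)P\bigr).$$
The form $\omega_j=z^jg_j\eta$ has orders $-\frac j7$ at $7P$ and $\frac j7-1$ at $-7P$,
measured on $E_s$. It has a simple zero at $(2j-7)P$, and no other zeros or poles. So
it is a holomorphic form on $C_s$, and the first claim follows.

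The deformations of $C_s$ with its $\mu_7$-action are those of the two-pointed curve
$(E_s,\pm7P)$, and $T$ dominates the moduli space of two-pointed curves of genus one.
Its cotangent space consists of the quadratic differentials with at most simple poles
at $\pm7P$. Up to a non-zero factor, $d\tau_j$ is the quadratic differential
$\omega_j\omega_{7-j}$. Its zeros are $\pm(7-2j)P$, so for $j=1,2,3$ no two of these
differentials are proportional.

The Lie algebra of the algebraic monodromy group of $H^1(A_s,\QQ)$ is semisimple. It
is non-zero because the period map is not constant. Over $\CC$ it lies in
$\mathfrak{sl}_2^3$, and it surjects onto each factor, since the factors are Galois
conjugate. If it were a proper subalgebra, then by Goursat's lemma two of the
irreducible local systems $V_1,V_2,V_3$ would be isomorphic on a finite cover of $T$.
An irreducible local system carries at most one polarizable variation of Hodge
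structure up to a shift (\cite{De2}), so two of the $\tau_j$ would differ by a
M\"obius transformation. We have just excluded this. Hence the monodromy is Zariski
dense in $\SL_2^3$, and it preserves the Zariski closure of the image of the period
map.
\end{proof}

\subsection{$L$-functions}

Let $s\in\mathcal S$. For a prime $\fq$ of $F$ of good reduction, let $a_\fq$ be the
trace of the geometric Frobenius on $V_1$. By the trace formula, $-a_\fq$ is the sum of
the values $\chi_\fq(h(Q))$ over the $\FF_\fq$-points $Q\neq\pm7P$ of $E_s$. Here
$\chi_\fq$ is the $7$-th power residue character, suitably normalized, and $h$ is
taken modulo $7$-th powers at $\pm P$. Therefore $a_\fq$ is an integer of $F^+$ and
\begin{equation}\label{equiv}
a_{\sigma\fq}=\sigma(a_\fq)\qquad\text{for }\sigma\in\operatorname{Gal}(F/\QQ).
\end{equation}

\begin{Lem}\label{modular}
For $s\in\mathcal S$ the two-dimensional representations of $G_{F^+}$ attached to
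$A_s$ come from a Hilbert cusp form of parallel weight $2$. They remain irreducible on
$G_F$.
\end{Lem}

\begin{proof}
Let $\rho$ be the member of this system at the prime of $F^+$ above $7$. Let $t_\fq$ be
the Frobenius trace of $E_s$. All $7$-th roots of unity are congruent to $1$ modulo
$1-\zeta$, and $\Nm\fq\equiv1\pmod 7$. So
$$a_\fq\equiv-(\Nm\fq+1-t_\fq-2)\equiv t_\fq\pmod{1-\zeta}.$$
Thus $\bar\rho$ and $E_s[7]$ have the same semisimplification on $G_F$.

Modulo $7$ the curve $E_s$ is the supersingular curve $y^2=x^3+x$. The inertia group of
$\QQ_7(\zeta)$ therefore acts on $E_s[7]$ by two distinct characters of order $8$,
which are exchanged by Frobenius. It follows that $\bar\rho$ is absolutely irreducible
on the decomposition group of $F$ at $7$.

In particular $\bar\rho$ is a twist of $E_s[7]|_{G_{F^+}}$. So it is modular, by
\cite{BCDT} and cyclic base change. An abelian variety with real multiplication has
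either potentially good or potentially toric reduction. In the second case $\bar\rho$
would be reducible at $7$. Hence $\rho$ is potentially Barsotti-Tate. Since
$\bar\rho$ is absolutely irreducible over $F^+(\zeta)=F$, the modularity lifting
theorem for potentially Barsotti-Tate representations (\cite{Ki}, in the form
completed in \cite{BGG}) shows that $\rho$ is modular.
\end{proof}

Fix $n\geq11$ and put
$$(e_1,\dots,e_6)=(0,\,2,\,4,\,n-5,\,n-3,\,n-1).$$
Then $e_j+e_{7-j}=n-1$, and the twelve numbers $e_j,\,e_j+1$ are distinct. The field
$F$ has class number one. Every ideal $\mathfrak a$ prime to $7$ has a generator
$\gamma$ congruent to a rational integer modulo $(1-\zeta)^2$, and $\gamma$ is unique
up to a real unit. Let $\epsilon$ be the quadratic character of
$\OO_F/(1-\zeta)=\FF_7$, and define
$$\psi(\mathfrak a)=\epsilon(\gamma)^{n-1}\prod_{j=1}^6\sigma_j(\gamma)^{e_j}.$$
For a real unit $u$ we have $\Nm_{F^+/\QQ}(u)=\epsilon(u)$, so $\psi$ is well defined.
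It is an algebraic Hecke character, and
\begin{equation}\label{psi}
\psi(\sigma\mathfrak a)=\sigma\psi(\mathfrak a),\qquad
\psi\overline\psi=\Nm^{n-1}.
\end{equation}
Let $\psi_p$ be its $p$-adic Galois character, and put
$$r_{s,p}=\operatorname{Ind}_{G_F}^{G_\QQ}(V_1\otimes\psi_p).$$

\begin{Pro}\label{cusp}
The system $(r_{s,p})_p$ is attached to a regular algebraic, essentially self-dual
cuspidal automorphic representation $\pi_{s,n}$ of $\GL_{12}(\mathbb A_\QQ)$ with
rational coefficients. It has weight $n$, and its non-zero Hodge numbers are
$h^{i,n-i}=1$ for $0\leq i\leq5$ and $n-5\leq i\leq n$. Its Frobenius polynomial at a
good prime $q$ is
\begin{equation}\label{euler}
\prod_{\fq\mid q}\Bigl(1-a_\fq\psi(\fq)\,t^{\deg\fq}
+\Nm\fq\cdot\psi(\fq)^2\,t^{2\deg\fq}\Bigr)\in\ZZ[t].
\end{equation}
\end{Pro}

\begin{proof}
Let $\Pi$ be the base change to $F$ of the form from Lemma~\ref{modular}, twisted by
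$\psi$. It is cuspidal. Its Hodge weights at the six embeddings of $F$ are the six
disjoint pairs $\{e_j,e_j+1\}$, so $\Pi$ is not isomorphic to any of its other Galois
conjugates. Hence its automorphic induction to $\QQ$ (\cite{AC}) is cuspidal. After the
usual normalizing twist it is regular algebraic, with the stated Hodge numbers and
Euler factors. By \eqref{equiv} and \eqref{psi}, the Galois group permutes the factors
of \eqref{euler}, so the coefficients are rational. Finally, the conjugate of
$V_1\otimes\psi_p$ under complex conjugation is its dual twisted by $\QQ_p(-n)$. So
$r_{s,p}\simeq r_{s,p}^\vee(-n)$.
\end{proof}

\begin{Def}\label{realize}
A Calabi-Yau $n$-fold $X$ over $\QQ$ \emph{realizes} $\pi_{s,n}$ if, for a resolution
$\widetilde X$ and every prime $p$, the representation $r_{s,p}$ embeds in
$H^n(\widetilde X_{\Qb},\Qb_p)$.
\end{Def}

This holds whenever the motive of $\pi_{s,n}$ is a submotive of $h^n(\widetilde X)$. By
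purity it also holds if the $r_{s,p}$ embed in the cohomology of $X$ itself.

\subsection{Primes of multiplicative reduction}\label{local}

From now on $p\equiv1\pmod7$, so that $F\subset\QQ_p$ and all our representations have
coefficients in $\QQ_p$. We normalize the valuation and the logarithm by $\ord p=1$ and
$\log p=0$. The six numbers $\psi(\fp)$, for $\fp\mid p$, are conjugate over $\QQ$. We
denote them by $\alpha_1,\dots,\alpha_6$, with $\ord\alpha_j=e_j$.

\begin{Def}
A two-dimensional representation $U$ of an open subgroup of $G_{\QQ_p}$ is \emph{of
type $j$} if over some finite extension, with residue field $\FF_{p^f}$, it is
semistable, $N\neq0$ on $\Dst(U)$, the eigenvalues of $\varphi^f$ are $\alpha_j^f$ and
$(p\alpha_j)^f$, and the filtration has jumps $e_j$ and $e_j+1$. If $w$ is an
eigenvector for $(p\alpha_j)^f$, the \emph{$\LL$-invariant} of $U$ is defined by
$$\Fil^{e_j+1}=\langle w+\LL(U)\,Nw\rangle.$$
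\end{Def}

This is the Fontaine-Mazur invariant. It does not change under restriction to an open
subgroup or under twisting by a character of finite order.

Let $\Omega_p\subset\ZZ_p^3$ be the set of $s$ such that, modulo $p$, the curve $E_s$ is
nodal, $c\neq0$ and $14P\neq O$. To count these residue classes, write the cubic as
$(x-\xi)^2(x+\nu^2)$ with $c=\xi\nu$. On the smooth locus $\mathbb G_m$ the point $P$ has
coordinate $(\nu-\theta)/(\nu+\theta)$, where $\theta^2=\xi+\nu^2$. For each $\nu\neq0$ at
most nine values of $\xi$ are excluded. Since $p\geq29$, the Haar measure satisfies
\begin{equation}\label{measure}
\mu(\Omega_p)\geq\frac{(p-1)(p-9)}{p^3}\geq\frac1{2p}.
\end{equation}

Let $\Omega_p^\circ\subset\Omega_p$ be the subset where the discriminant is non-zero. For
$s\in\Omega_p^\circ$ the cover $C_s\to E_s$ extends to a tame cover of the Weierstrass
model, branched along two disjoint sections of the smooth locus. Its special fibre is a
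rational curve with seven nodes. So the Jacobian of $C_s$ has toric reduction, and each
$V_j$ is semistable over $\QQ_p$ with $N\neq 0$. The Frobenius eigenvalues of $V_j$ are $1$
and $p$, up to a root of unity.

The six conjugates of $\psi_p$ are crystalline on $G_{\QQ_p}$, with Frobenius eigenvalues
$\alpha_1,\dots,\alpha_6$. Therefore, for $s\in\mathcal S\cap\Omega_p$,
\begin{equation}\label{split}
r_{s,p}|_{G_{\QQ_p}}=U_1\oplus\dots\oplus U_6,\qquad U_j\text{ of type }j.
\end{equation}
Each $U_j$ is a twist of one of the eigenspaces by a character, and neither the index of
the eigenspace nor the character depends on $s$. So $U_j$ is defined for all
$s\in\Omega_p^\circ$. Complex conjugation exchanges the indices $j$ and $7-j$. Hence
$U_1,U_2,U_3$ are twists of $V_1,V_2,V_3$ in some order. We put
$$\LL(s)=\bigl(\LL(U_1),\LL(U_2),\LL(U_3)\bigr)\in\QQ_p^3.$$

\begin{Lem}\label{birat}
Let $s\in\mathcal S\cap\Omega_p$ and suppose that $X$ realizes $\pi_{s,n}$. Let $Z$ be a
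smooth projective variety over a number field which is birational to $X$ over $\Qb$. Then
$r_{s,p}$ embeds in $H^n(Z_{\Qb},\QQ_p)$ as a representation of some open subgroup of
$G_\QQ$.
\end{Lem}

\begin{proof}
Over a number field $k\supset F$ choose a smooth projective variety $Z'$ with birational
morphisms to $\widetilde X$ and $Z$. Then $r_{s,p}$ embeds in $H^n(Z')=H^n(Z)\oplus H'$.
Since $h^{n,0}$ is a birational invariant, $H'$ does not have the Hodge-Tate weight $0$ at
any place above $p$.

On $G_k$ the representation $r_{s,p}$ is the sum of the six conjugates of
$V_1\otimes\psi_p$. They are semisimple by Faltings' theorem and indecomposable because
$N\neq0$, so they are irreducible. Each of them has the Hodge-Tate weight $0$ at some
place above $p$. Hence the projection $r_{s,p}\to H'$ is zero.
\end{proof}

\section{$\LL$-invariants in families}

\subsection{The semistable period map}

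Let $\kappa=\FF_{p^f}$, $W=W(\kappa)$, $K_0=W[1/p]$, and let $K/K_0$ be a finite totally
ramified extension. Let $S$ be a smooth $W$-scheme with a relative simple normal crossing
divisor $\partial S$, and let $\XX\to S$ be projective, log smooth, saturated and vertical.
Fix $z\in S(\kappa)$ and coordinates $t_1,\dots,t_d$ at $z$ with
$\partial S=\{t_1\cdots t_r=0\}$. They identify the residue disc of $z$ with the open unit
polydisc $\mathbb D$.

The next statement is a standard consequence of the semistable comparison theorem. We
recall its derivation. The sign of $N$ is chosen so that it is the residue of the
Gauss-Manin connection.

\begin{Pro}\label{periodmap}
For each $k$ there are a $K_0$-vector space $D$ with a Frobenius $\varphi$, commuting
nilpotent operators $N_1,\dots,N_r$ with $N_i\varphi=p\varphi N_i$, and a rigid analytic map
$\Phi$ from the whole of $\mathbb D$ to a flag variety of $D$, with the following
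properties.
\begin{enumerate}
\item For $t\in\mathbb D(K)$ with $t_1\cdots t_r\neq0$, the representation
$H^k(\XX_{t,\Qb_p},\QQ_p)$ is semistable. Its filtered module is $(D,\varphi)$ with
\begin{equation}\label{dst}
N=\sum_{i=1}^r\ord(t_i)N_i,\qquad
\Fil^\bullet=\exp\Bigl(\sum_{i=1}^r\log(t_i)N_i\Bigr)\Phi^\bullet(t).
\end{equation}
\item Near any point with $t_1\cdots t_r\neq0$, the filtration in \eqref{dst} is the Hodge
filtration written in a horizontal frame of the Gauss-Manin connection.
\end{enumerate}
\end{Pro}

\begin{proof}
Let $\HH$ be the relative logarithmic de Rham cohomology in degree $k$ over
$W[[t_1,\dots,t_d]][1/p]$. It is locally free, and the Hodge filtration is a filtration by
subbundles (\cite{IKN}). As log crystalline cohomology, $\HH$ has a horizontal Frobenius
isomorphism with respect to $t_i\mapsto t_i^p$ (\cite[\S2]{HK}). Let $D$ be its fibre at the
origin and let $N_i$ be the residues. By Dwork's trick there is a unique
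Frobenius-equivariant trivialization $\HH|_{\mathbb D}\simeq D\otimes\OO_{\mathbb D}$ which is
the identity at the origin. In it the connection is $d+\sum N_i\,dt_i/t_i$. Let $\Phi$ be
the Hodge filtration in this trivialization. The horizontal sections are
$\exp(-\sum\log(t_i)N_i)w$ with $w\in D$, which proves (2).

Let $\varpi$ be a uniformizer of $K$. Lift the point $t$ along $W[[u]]\to\OO_K$,
$u\mapsto\varpi$. For $i\leq r$ send $t_i$ to $[c_i]u^{m_i}\varepsilon_i(u)$, where $[c_i]$
is a Teichm\"uller unit and $\varepsilon_i(0)=1$. Send the other coordinates into $uW[[u]]$.
The pull-back of $\XX$ to $\OO_K$ is log smooth and vertical, with special fibre of Cartier
type, so the semistable comparison theorem applies (\cite{Ts}, \cite{Ni}).

The Hyodo-Kato cohomology is the fibre at $u=0$ of the pull-back of $\HH$. This is
$(D,\varphi)$, with residue $\sum m_iN_i$. The Hyodo-Kato isomorphism attached to $\varpi$ is
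the value at $u=\varpi$ of the trivialization which is the identity at $u=0$ and in which the
connection is $d+(\sum m_iN_i)\,du/u$ (\cite[\S\S4--5]{HK}). This trivialization differs from
the previous one by $\exp(\sum\log(\varepsilon_i)N_i)$. Passing from $\varpi$ to the
normalization $\ord p=1$, $\log p=0$ gives \eqref{dst}.
\end{proof}

\begin{Lem}\label{rational}
If $S$ is projective, then the characteristic polynomial of $\varphi^f$ on $D$ has rational
coefficients.
\end{Lem}

\begin{proof}
Choose a curve in $S_\kappa$ which is smooth at $z$ and transversal there to each component of
$\partial S$. Pull back the relative log crystalline cohomology to its normalization. We obtain
a logarithmic $F$-isocrystal on a smooth projective curve, with fibre $D$ at $z$. Its
restriction to the complement of the boundary is overconvergent. By \cite{KM}, its Frobenius
polynomials at the closed points of this complement are rational and equal to the $\ell$-adic
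ones. A compatible system on a curve over a finite field is also compatible at the points at
infinity: see \cite[Thm.~9.8]{De1} for the $\ell$-adic members and \cite[\S2]{CL} for the
isocrystal. Hence the Weil-Deligne representation at $z$ has rational traces.
\end{proof}

\subsection{$\LL$-invariants of Calabi-Yau varieties}

Fix an admissible family and an integer $\delta$. Call a point $b\in B(\Qb_p)$ \emph{special}
if it has degree at most $\delta$ over $\QQ_p$ and, after restriction to an open subgroup,
$H^n(\XX_{b,\Qb_p},\QQ_p)$ contains subrepresentations $U_1,\dots,U_6$ of types $1,\dots,6$.
Let $\Lambda_p$ be the closure of the set of all vectors
$(\LL(U_1),\LL(U_2),\LL(U_3))\in\QQ_p^3$ which arise from special points.

\begin{Thm}\label{thin}
For all but finitely many $p\equiv1\pmod 7$ there is a non-zero polynomial
$R\in\Qb_p[x_1,x_2,x_3]$ such that the projection of $\Lambda_p\setminus\{R=0\}$ to the first
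two coordinates has measure zero in $\QQ_p^2$.
\end{Thm}

\begin{proof}
For all but finitely many $p$, the field of definition of the family is unramified at $p$ and
the family has a model as in Prop.~\ref{periodmap}, with $S$ projective. All special points are
defined over one finite extension $K$ of $\QQ_p$. They lie in finitely many residue discs, and
the conclusion is stable under finite unions. So we fix one residue disc $\mathbb D$ containing
a special point, and apply Prop.~\ref{periodmap} with $k=n$. We extend scalars to a
sufficiently large finite extension $K'$ of $K$.

\smallskip
\emph{Step 1. The subspaces $\Dst(U_j)$ of $D$ do not depend on the special point.}
For $\beta\in\Qb^\times$, let $D[\beta]$ be the sum of the generalized eigenspaces of
$\varphi^f$ whose eigenvalue is $\beta^f$ times a root of unity. By Lemma~\ref{rational},
$\dim D[\beta]$ depends only on the Galois orbit of $\beta$.

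The filtered module of a special point is weakly admissible, its jumps lie in $[0,n]$, and
$h^{n,0}=h^{0,n}=1$. So the slopes of $D$ lie in $[0,n]$, and the slopes $0$ and $n$ have
multiplicity at most one. The numbers $\alpha_1/p$, $\alpha_1$ and $p\alpha_6$ have valuations
$-1$, $0$ and $n$. Since all $\alpha_j$ are conjugate, for every $j$ we get
$$D[\alpha_j/p]=0,\qquad\dim D[\alpha_j]\leq1,\qquad\dim D[p\alpha_j]\leq1.$$
Therefore at every special point $\Dst(U_j)$ is, after extension of scalars, the plane
$$W_j=D[\alpha_j]\oplus D[p\alpha_j]=\langle w_j^-,w_j^+\rangle,$$
with the induced filtration. Moreover $N_iD[\beta]\subset D[\beta/p]$. So each $N_i$ preserves
$W_j$, and $N_iw_j^-=0$, $N_iw_j^+=c_{ij}w_j^-$ for some constants $c_{ij}$.

\smallskip
\emph{Step 2. The special points lie on finitely many analytic curves.}
At a special point the line $\Fil^n$ lies in $W_6$, because $U_6$ has the jump $n$. Since all
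$N_i$ preserve $W_6$, the special points lie in
$$Z=\{t\in\mathbb D\colon\Phi^n(t)\subset W_6\}.$$
This is a closed analytic subset of the whole polydisc, including the boundary divisor. By
Prop.~\ref{periodmap}(2) and the injectivity of \eqref{top}, the map $t\mapsto\Fil^n$ is an
immersion near each point of $B$. It sends $Z$ into the projective line $\PP(W_6)$. Hence every
irreducible component of $Z$ which meets $B$ has dimension at most one.

The set $\mathbb D(K)$ lies in a closed polydisc of radius less than one, in which $Z$ has
finitely many components. By Step 1 a special point determines its vector of $\LL$-invariants,
so we may discard finitely many points. It remains to consider the special points on the
normalization $Y$ of one component, where $Y$ is an affinoid curve containing infinitely many
of them.

\smallskip
\emph{Step 3. A formula for the $\LL$-invariants.}
At each special point, $W_j\cap\Phi^{e_j+1}$ is a line different from $\langle w_j^-\rangle$.
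So the same holds outside a finite subset of $Y$, and this line is spanned by
$w_j^++h_jw_j^-$, for a meromorphic function $h_j$ on $Y$. By \eqref{dst},
$$\LL(U_j)=\frac{h_j+\sum_ic_{ij}\log t_i}{\sum_ic_{ij}\ord t_i},$$
and the denominator does not vanish at special points.

Cover the compact set $Y(K')$ by finitely many closed discs with coordinate $u$, so small that
on each of them $h_j$ is a convergent Laurent series with finite principal part, and
$t_i=u^{m_i}\varepsilon_i(u)$ for $i\le r$, with $\ord\varepsilon_i$ constant and
$\log\varepsilon_i$ a convergent power series. On such a disc, for $u\neq0$,
\begin{equation}\label{formula}
\LL(U_j)=\frac{g_j(u)+c_j\log u}{d_j+c_j\ord u}.
\end{equation}
Here $g_j$ is meromorphic, and $c_j,d_j$ are constants. We may assume $(c_j,d_j)\neq(0,0)$,
since otherwise the punctured disc has no special points.

\smallskip
\emph{Step 4. Limits of the values \eqref{formula}.}
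Let $x,y$ be indeterminates. The three rational functions $(g_j+c_jx)/(d_j+c_jy)$, $j=1,2,3$,
are algebraically dependent over the field $K'(g_1,g_2,g_3)$. Clear denominators in a relation
and multiply by a power of $u$. We obtain a polynomial $R(u;x_1,x_2,x_3)$, with coefficients
holomorphic in $u$, such that $R(0;\cdot)\neq0$ and
$$R\bigl(u;\LL(U_1),\LL(U_2),\LL(U_3)\bigr)=0$$
at all special points of the punctured disc.

Consider a convergent sequence of vectors of $\LL$-invariants coming from this disc. After
passing to a subsequence, the corresponding points converge to some $u_0$. If $u_0=0$, the limit
is a zero of $R(0;\cdot)$. If $u_0\neq0$, then $\ord u$ is eventually constant, and the limit is
the value at $u_0$ of the map \eqref{formula}, which is analytic near $u_0$.

By Weierstrass preparation, two germs of analytic functions of one variable satisfy a non-zero
analytic relation. The zeros in $\QQ_p^2$ of a non-zero convergent power series have measure
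zero. Countably many neighbourhoods cover the punctured disc, so the limits of the second kind
project to a set of measure zero. We take for $R$ the product of the polynomials $R(0;\cdot)$
over all discs.
\end{proof}

\subsection{$\LL$-invariants of the cusp forms}

\begin{Pro}\label{null}
The map $\LL\colon\Omega_p^\circ\to\QQ_p^3$ is locally analytic and nowhere locally constant. If
$\Lambda_p$ satisfies the conclusion of Thm.~\ref{thin}, then $\LL^{-1}(\Lambda_p)$ has measure
zero.
\end{Pro}

\begin{proof}
At a residue class in $\Omega_p$ the discriminant is a smooth divisor in $\mathbb A^3_{\ZZ_p}$,
and the curves $C_s$ form a semistable family. We apply Prop.~\ref{periodmap} with $k=r=1$. The
group $\mu_7$ acts compatibly on all the data. On a small ball in $\Omega^\circ_p$ the number
$\ord t_1$ is constant, so $\varphi$ and $N$ are constant. The $\LL$-invariant of $V_j$ is then an
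affine coordinate of its Hodge line in a horizontal frame. In particular it is analytic.

Centre the ball at a point of $\ZZ^3$. The $p$-adic and the complex period maps are given there by
the same formal power series with algebraic coefficients, up to projective transformations of the
three factors, since both solve the Gauss-Manin equation (cf.\ \cite[\S3]{LV}). By
Lemma~\ref{periods}, $R\circ\LL$ is not identically zero on the ball. By the same lemma, the first
two coordinates of $\LL$ define a submersion outside a proper analytic subset. Proper analytic
subsets have measure zero, and so does the preimage of a set of measure zero under a submersion.
Countably many balls cover $\Omega_p^\circ$.
\end{proof}

\section{Proof of the main theorem}

\begin{Thm}\label{main}
Let $n\geq 11$. For every $s\in\mathcal S$ the representation $\pi_{s,n}$ is a regular algebraic,
essentially self-dual cusp form on $\GL_{12}$ over $\QQ$, of motivic weight $n$ and with rational
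coefficients. For every $v$, the set of $s\in\mathcal S$ such that $\pi_{s,n}$ is realized by a
Calabi-Yau $n$-fold over $\QQ$ of degree at most $v$ has density zero.
\end{Thm}

\begin{proof}
The first statement is Prop.~\ref{cusp}. Let $\mathcal R$ be the set in the second statement. Take
$\delta$ and the admissible families given by Prop.~\ref{param}, and let $\Lambda_p$ now denote the
union of their sets $\Lambda_p$. There is $p_0$ such that $\Lambda_p$ satisfies the conclusion of
Thm.~\ref{thin} for all primes $p\geq p_0$ with $p\equiv1\pmod7$.

Let $s\in\mathcal R\cap\Omega_p$, and let $X$ be a variety of degree at most $v$ realizing
$\pi_{s,n}$. It is birational to a fibre $\XX_b$, with $b$ of degree at most $\delta$. By
Lemma~\ref{birat} and \eqref{split}, the point $b$ is special and $\LL(s)\in\Lambda_p$. Therefore
$\mathcal R$ is contained in the set
$$\Sigma_p=(\ZZ_p^3\setminus\Omega_p^\circ)\cup\LL^{-1}(\Lambda_p).$$
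This set is closed in $\ZZ_p^3$. By Prop.~\ref{null} and \eqref{measure}, its measure is at most
$1-\frac1{2p}$.

A closed subset of $\ZZ_p^3$ is contained in a finite union of residue classes of arbitrarily close
measure. By the Chinese remainder theorem, for every $M$ the upper density of $\mathcal R$ is at most
$$\prod_{\substack{p_0\leq p\leq M\\ p\equiv1\ (\mathrm{mod}\ 7)}}\Bigl(1-\frac1{2p}\Bigr).$$
By Dirichlet's theorem this product tends to zero as $M\to\infty$.
\end{proof}

\begin{Cor}
Let $n\geq 11$ and $m\geq 2$. For all $s\in\mathcal S$ outside a set of density zero, $\pi_{s,n}$ is
not realized by any Calabi-Yau $n$-fold $X$ over $\QQ$ which has a group $G$ of at most $m$ geometric
automorphisms with $X_{\Qb}/G$ rationally connected. These cusp forms fall into infinitely many
classes up to twist.
\end{Cor}

\begin{proof}
The first statement follows from Prop.~\ref{BV} and Thm.~\ref{main}. For the second, fix one prime
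$p$ as in the last proof. The set $\ZZ_p^3\setminus\Sigma_p$ is open and non-empty, and none of its
points in $\mathcal S$ gives a realized form. These points are dense in it, so by Prop.~\ref{null}
the map $\LL$ takes infinitely many values on them. Twisting by a character of finite order does not
change $\LL$.
\end{proof}

\begin{thebibliography}{BCDT}

\bibitem[AK]{AK} D.~Abramovich, K.~Karu, \emph{Weak semistable reduction in characteristic 0},
Invent. Math. 139 (2000).

\bibitem[Am]{Am} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration},
Compos. Math. 141 (2005).

\bibitem[AC]{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and the advanced theory
of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[BGG]{BGG} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, \emph{Congruences between Hilbert modular
forms: constructing ordinary lifts}, Duke Math. J. 161 (2012).

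\bibitem[Bi]{Bi} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[Bo]{Bo} C.~Borcea, \emph{K3 surfaces with involution and mirror pairs of Calabi-Yau
manifolds}, in: Mirror symmetry II, AMS/IP, 1997.

\bibitem[BCDT]{BCDT} C.~Breuil, B.~Conrad, F.~Diamond, R.~Taylor, \emph{On the modularity of
elliptic curves over $\QQ$: wild 3-adic exercises}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Bu]{Bu} D.~Burek, \emph{Higher dimensional analogon of Borcea-Voisin Calabi-Yau manifolds,
their Hodge numbers and $L$-functions}, arXiv preprint, 2021.

\bibitem[CL]{CL} B.~Chiarellotto, C.~Lazda, \emph{Around $\ell$-independence},
Compos. Math. 154 (2018).

\bibitem[CH]{CH} S.~Cynk, K.~Hulek, \emph{Higher-dimensional modular Calabi-Yau manifolds},
Canad. Math. Bull. 50 (2007).

\bibitem[De1]{De1} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions
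$L$}, Lecture Notes in Math. 349, 1973.

\bibitem[De2]{De2} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie},
Progr. Math. 67, 1987.

\bibitem[ES]{ES} N.~Elkies, M.~Sch\"utt, \emph{Modular forms and K3 surfaces},
Adv. Math. 240 (2013).

\bibitem[El]{El} J.~Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. 162 (2001).

\bibitem[vG]{vG} B.~van Geemen, \emph{Half twists of Hodge structures of CM-type},
J. Math. Soc. Japan 53 (2001).

\bibitem[GY]{GY} F.~Gouv\^ea, N.~Yui, \emph{Rigid Calabi-Yau threefolds over $\QQ$ are modular},
Expo. Math. 29 (2011).

\bibitem[HJ]{HJ} J.~Han, C.~Jiang, \emph{Birational boundedness of rationally connected log
Calabi-Yau pairs with fixed index}, arXiv preprint, 2022.

\bibitem[HKS]{HKS} K.~Hulek, R.~Kloosterman, M.~Sch\"utt, \emph{Modularity of Calabi-Yau varieties},
arXiv:math/0601238.

\bibitem[HK]{HK} O.~Hyodo, K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with
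logarithmic poles}, Ast\'erisque 223 (1994).

\bibitem[IKN]{IKN} L.~Illusie, K.~Kato, C.~Nakayama, \emph{Quasi-unipotent logarithmic
Riemann-Hilbert correspondences}, J. Math. Sci. Univ. Tokyo 12 (2005).

\bibitem[KM]{KM} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann hypothesis for
varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Ka]{Ka} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber
spaces}, J. Reine Angew. Math. 363 (1985).

\bibitem[Ki]{Ki} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity},
Ann. of Math. 170 (2009).

\bibitem[LV]{LV} B.~Lawrence, A.~Venkatesh, \emph{Diophantine problems and $p$-adic period
mappings}, Invent. Math. 221 (2020).

\bibitem[Me]{Me} J.-F.~Mestre, \emph{Familles de courbes hyperelliptiques \`a multiplications
r\'eelles}, Progr. Math. 89, 1991.

\bibitem[Ni]{Ni} W.~Nizio\l, \emph{Semistable conjecture via $K$-theory}, Duke Math. J. 141 (2008).

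\bibitem[PR]{PR} K.~Paranjape, D.~Ramakrishnan, \emph{Modular forms and Calabi-Yau varieties},
in: Arithmetic and geometry, London Math. Soc. Lecture Note Ser. 420, 2015.

\bibitem[Ts]{Ts} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the
semi-stable reduction case}, Invent. Math. 137 (1999).

\bibitem[Vo]{Vo} C.~Voisin, \emph{Miroirs et involutions sur les surfaces K3},
Ast\'erisque 218 (1993).

\bibitem[Xu]{Xu} K.~Xu, \emph{Picard ranks and Hodge numbers of Calabi-Yau varieties},
arXiv:2611.30618.

\end{thebibliography}

\end{document}
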